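\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Transition to chaos for systems of randomly coupled nonlinear differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the system $\partial_t u=-u+gX\tanh(u)$, where $X$ is a large random matrix with independent centered entries. Sompolinsky, Crisanti and Sommers predicted in 1988 that it becomes chaotic at $g=1$. In the limit of large dimension we prove that for every $g>1$ perturbations grow exponentially and the autocorrelation decays exponentially, uniformly in time. For $g$ in an interval $(1,g_0)$ we prove the full prediction: the autocorrelation converges to their stationary solution, and the Lyapunov exponent is given by their formula. At $g=1$ the mean square of the solution decays like $1/(4t)$.
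\end{abstract}

{\bf AMS Subject Classification (2020):} \texttt{60B20}, \texttt{82C32}, \texttt{35B40}.

\section{Introduction}

The subject of this paper is the nonlinear system
\begin{equation}\label{ode}
\partial_t u_t=-u_t+gX\phi(u_t),\qquad u_t\in\R^N .
\end{equation}
The matrix $X$ has independent entries of variance $1/N$, the constant $g$ is positive, and $\phi$ is a sigmoid such as $\tanh$, applied to each coordinate. This is the standard model of a recurrent neural network with random connections.

The linear case $\phi(x)=x$ is a question about functions of $X$ and $X^*$. Erd\H{o}s, Kr\"uger and Renfrew \cite{EKR} proved, for general variance profiles, that at $g=1$ the squared norm of the solution decays like $t^{-1/2}$, as computed for Gaussian matrices in \cite{CM}. For $g>1$ the linear solution grows without bound, and the behavior of the network is decided by the nonlinearity.

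Sompolinsky, Crisanti and Sommers \cite{SCS} described this regime by dynamical mean field theory; see \cite{CS} for a detailed account. They assumed that the network reaches a stationary state. Its autocorrelation then solves Newton's equation in a potential which depends on the unknown variance, and there is a continuum of constant and periodic solutions, together with a single decaying one. They selected the decaying solution by a replica stability argument, and expressed the Lyapunov exponent through the ground state of a Schr\"odinger operator. This stationary state is the starting point of a large physics literature, including the recent calculations of the whole Lyapunov spectrum \cite{Cl,WD}.

On bounded time intervals the mean field description is a theorem in many settings; see \cite{BG,MS,CT} and the recent account \cite{To}. Much less is known at long times. In discrete time the mean field equations reduce to recursions in finitely many variables. In continuous time they form a nonlinear hyperbolic equation in two time variables, whose coefficients depend on the diagonal values of the solution. Faugeras, Touboul and Cessac \cite{FTC} constructed a unique stationary solution under a smallness condition. For $g>1$, convergence to the decaying solution was observed numerically in \cite{TEFC}. To our knowledge, neither this convergence nor the decay of the autocorrelation of \eqref{ode} has been proved for any $g>1$.

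We analyze the initial value problem with no stationarity assumption, letting first $N\to\infty$ and then $t\to\infty$. For every $g>1$ we prove that perturbations grow exponentially, that nearby initial conditions lead to asymptotically orthogonal trajectories, and that the autocorrelation decays exponentially. This excludes all stationary solutions except the one selected in \cite{SCS}. For $g$ in an interval $(1,g_0)$ we prove convergence to that solution and the formula for the Lyapunov exponent. For $g\ge g_0$ we obtain these last two statements only under the hypothesis that the variance has a limit. At $g=1$ we find that the nonlinearity changes the exponent $1/2$ of \cite{EKR} to $1$.

For general $g$ we derive the decay of correlations from the sensitivity to initial conditions. We split the covariance into the part that survives a small resampling of $u_0$ and the part that does not, in the spirit of noise sensitivity \cite{BKS}. Both parts are positive semidefinite, and the passage from the first to the second takes a bounded time, which we can place midway between any two given times. Near $g=1$ the mean field equation is a singular perturbation of a nonlocal heat equation. We prove convergence for that equation by a gradient bound and a Lyapunov function, and transfer it to fixed $g$ by a uniqueness theorem for ancient solutions.

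\section{Assumptions and Main Results}

\begin{assumption}\label{ass}
The matrix, the initial value and the nonlinearity satisfy the following:
\begin{enumerate}
\item[(1)] (Couplings) The entries of $X$ are real and independent, with $\E x_{ij}=0$, $\E x_{ij}^2=1/N$ and $\E|x_{ij}|^p\le\varphi_pN^{-p/2}$ for every $p$, with constants $\varphi_p$ independent of $N$.
\item[(2)] (Initial value) The vector $u_0$ is independent of $X$ and has independent centered Gaussian entries of variance $q_0>0$.
\item[(3)] (Sigmoid) The function $\phi$ is odd, bounded and concave on $[0,\infty)$. Moreover $\phi'(x)=\int\cos(kx)\,\nu(\dd k)$ for a probability measure $\nu$ with finite moments and $\int k^2\nu(\dd k)=2$.
\end{enumerate}
\end{assumption}

This assumption is in force throughout. Item (3) holds for $\tanh$, with $\nu(\dd k)=k\,\dd k/(2\sinh(\pi k/2))$, and after rescaling for the error function and $\arctan$. We write $A\lesssim B$ if $A\le KB$. The positive constants $K,\kappa,\mu$ may change from line to line and, unless we say otherwise, depend only on $g,\phi,q_0$.

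Let $\zeta\in\R^N$ be a standard Gaussian vector independent of $(X,u_0)$. For $\theta\in[0,1]$ let $u^\theta_t$ solve \eqref{ode} with the same $X$ and with $u_0^\theta=\theta u_0+\sqrt{q_0(1-\theta^2)}\,\zeta$. Let $J_t=\partial u_t/\partial u_0$ be the Jacobian of the flow. We study
\begin{equation}\label{limits}
C^\theta(t,s):=\lim_{N\to\infty}\frac1N\,u_t\cdot u_s^\theta,\qquad
M(t):=\lim_{N\to\infty}\frac1N\tr J_t^*J_t ,
\end{equation}
and in particular the autocorrelation $C:=C^1$ and the variance $q(t):=C(t,t)$. By Lemma \ref{lem:limit} below, the limits exist in probability and do not depend on the distribution of the entries of $X$. The exponential growth rate of $M^{1/2}$ is the Lyapunov exponent in the sense of mean field theory.

\begin{theorem}\label{thm:chaos}
For every $g>1$ there are $K,\mu>0$ such that for all $t,s\ge0$ and $\theta\in[0,1)$,
\begin{enumerate}
\item[(1)] $K^{-1}\le q(t)\le K$;
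\item[(2)] $M(t)\ge K^{-1}\ee^{\mu t}$;
\item[(3)] $0\le C^\theta(t,t)\le K(1-\theta)^{-1}\ee^{-\mu t}$;
\item[(4)] $0<C(t,s)\le K\ee^{-\mu|t-s|}$.
\end{enumerate}
\end{theorem}

To describe the stationary state, let $(x,x')$ be a centered Gaussian pair with variances $q,q'$ and covariance $y$, and set
\[
F(y;q,q'):=g^2\,\E\,\phi(x)\phi(x'),\qquad F':=\partial_yF=g^2\,\E\,\phi'(x)\phi'(x').
\]
Let $\Phi$ be a primitive of $\phi$ and $Z$ a standard Gaussian variable. For $g>1$ define $q_*>0$ and $\Delta:\R\to\R$ by
\begin{equation}\label{scs}
q_*^2=2g^2\Var\Phi(\sqrt{q_*}Z),\qquad
\Delta''=\Delta-F(\Delta;q_*,q_*),\quad\Delta(0)=q_*,\quad\Delta'(0)=0 .
\end{equation}
In Section \ref{sec:stat} we check that $q_*$ exists and is unique, and that $\Delta$ is positive and decays exponentially. Finally, let $W(\tau):=F'(\Delta(\tau);q_*,q_*)$ and let $E$ be the top of the spectrum of $\partial_\tau^2+W$ on $L^2(\R)$.

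\begin{theorem}\label{thm:conv}
There is $g_0>1$, depending only on $\phi$ and $q_0$, such that for every $g\in(1,g_0)$,
\begin{equation}\label{main}
\lim_{t\to\infty}\,\sup_{\tau\ge0}\big|C(t+\tau,t)-\Delta(\tau)\big|=0,\qquad
\lim_{t\to\infty}\frac{\log M(t)}{2t}=\sqrt E-1>0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:crit}
If $g=1$, then $\lim_{t\to\infty}t\,q(t)=1/4$ for every $q_0>0$.
\end{theorem}

\begin{remark}
The limits \eqref{main} are exact at fixed $g$, but our proof gives no numerical value for $g_0$. The threshold $g=1$ is sharp. Indeed, \eqref{bessel} below shows that $q(t)/q_0$ and $M(t)$ are at most $\ee^{-2t}I_0(2gt)$, where $I_0$ is the modified Bessel function, and this tends to zero for $g\le1$.
\end{remark}

We now state the three lemmas behind Theorem \ref{thm:conv}. For functions on $[0,\infty)^2$ we write
\[
(\cI f)(t,s):=\int_0^t\!\!\int_0^s\ee^{t'+s'-t-s}f(t',s')\,\dd s'\dd t',\qquad
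F[Y](t,s):=F\big(Y(t,s);q(t),q(s)\big),
\]
and we define $F'[Y]$ in the same way. The first lemma is the mean field limit. It is deduced from known results in the appendix.

\begin{lemma}\label{lem:limit}
The limits \eqref{limits} exist in probability and are determined by $g,\phi,q_0$. We have $M(t)=M(t,t)$, where
\begin{equation}\label{mfe}
C^\theta=\theta q_0\,\ee^{-t-s}+\cI F[C^\theta],\qquad
M(t,s)=\ee^{-t-s}+\cI\big(F'[C]M\big)(t,s).
\end{equation}
\end{lemma}

The second lemma identifies the only possible long time limit. It is proved in Section \ref{sec:stat}, after Theorem \ref{thm:chaos}.

\begin{lemma}\label{lem:select}
Let $g>1$ be arbitrary. If $q(t)$ converges as $t\to\infty$, then \eqref{main} holds.
\end{lemma}

The third lemma is proved in Section \ref{sec:near}, together with Theorem \ref{thm:crit}.

\begin{lemma}\label{lem:near}
Every sequence $g_n\downarrow1$ has a subsequence such that, for each of its members, $q(t)$ converges as $t\to\infty$.
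\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Lemma \ref{lem:near}, the values $g>1$ for which $q(t)$ fails to converge do not accumulate at $1$. For all other $g>1$, Lemma \ref{lem:select} gives \eqref{main}.
\end{proof}

\section{Mean Field Equation}

\subsection{Construction of the solution}\label{sec:constr}

Inserting $\phi(x)=\int k^{-1}\sin(kx)\,\nu(\dd k)$ in the definition of $F$ gives
\begin{equation}\label{series}
F(y;q,q')=g^2\iint\frac{\sinh(kly)}{kl}\,\ee^{-(k^2q+l^2q')/2}\,\nu(\dd k)\nu(\dd l)=\sum_{n\text{ odd}}b_n(q)b_n(q')\,y^n ,
\end{equation}
where $b_n(q):=g(n!)^{-1/2}\int k^{n-1}\ee^{-k^2q/2}\nu(\dd k)$ is positive and has negative derivative. With $b:=b_1$ we write
\begin{equation}\label{defR}
F(y;q,q')=b(q)b(q')\big(y+y^3R(y;q,q')\big).
\end{equation}
The function $R$ is positive and independent of $g$, and $R(0;0,0)=2/3$. Since $|kly|\le(k^2q+l^2q')/2$, it is continuously differentiable up to the boundary of the set $|y|\le\sqrt{qq'}$. We also note that $b(q)=g(1-q+O(q^2))$ and $0<F'\le g^2$.

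Let $H$ be a separable real Hilbert space of infinite dimension. Let $\mathsf Z:H\to L^2(\Omega)$ be a linear isometry onto a space of centered Gaussian variables, with $L^2(\Omega)$ separable. Fix orthonormal vectors $h_0,h_1\in H$ and a linear isometry $\iota:L^2(\Omega)\to\{h_0,h_1\}^\perp$. The map $\Psi(x):=g\,\iota\,\phi(\mathsf Z(x))$ is bounded and Lipschitz on $H$, and
\[
\langle\Psi(x),\Psi(y)\rangle=F\big(\langle x,y\rangle;|x|^2,|y|^2\big).
\]
Let $x^\theta_t$ solve
\begin{equation}\label{hilbert}
\partial_tx_t^\theta=-x_t^\theta+\Psi(x_t^\theta),\qquad x_0^\theta=\sqrt{q_0}\,\big(\theta h_0+\sqrt{1-\theta^2}\,h_1\big),
\end{equation}
and put $x_t:=x_t^1$. Induction along the Euler scheme shows that $\langle x^\theta_t,x^\theta_s\rangle$ does not depend on $\theta$. Hence $C^\theta(t,s):=\langle x_t,x_s^\theta\rangle$ solves the first equation in \eqref{mfe}. The second one is a linear Volterra equation and defines $M(t,s)$. We work with these functions from now on, and show in the appendix that they are the limits \eqref{limits}.

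\subsection{Linear equations}

For a bounded function $V\ge0$ define the Green function
\begin{equation}\label{green}
G_V(t,s;t',s'):=\ee^{t'+s'-t-s}\sum_{k\ge0}\ \int\limits_{t'<t_1<\dots<t_k<t}\ \ \int\limits_{s'<s_1<\dots<s_k<s}\ \prod_{i=1}^kV(t_i,s_i)\,\dd s_i\dd t_i .
\end{equation}
It is increasing in $V$, and $Y=G_V(\cdot,\cdot\,;0,0)$ is the unique locally bounded solution of $Y=\ee^{-t-s}+\cI(VY)$. If $V(t,s)=\beta(t)\beta(s)$, then
\begin{equation}\label{bessel}
G_V(t,s;t',s')=\ee^{t'+s'-t-s}\,I_0\Big(2\Big(\int_{t'}^t\beta\int_{s'}^s\beta\Big)^{1/2}\Big).
\end{equation}
Recall that $I_0(x)\le\ee^x$ and that $\sqrt{2\pi x}\,\ee^{-x}I_0(x)\to1$ as $x\to\infty$.

We say that $Y$ \emph{has source} $f$ if $f\ge0$ is locally bounded and $Y=y_0\ee^{-t-s}+\cI f$ with $y_0\ge0$. Then $\ee^{t+s}Y$ is nondecreasing in each variable, and for $t,s\ge a$,
\[
\ee^{t+s}Y(t,s)\ge\ee^{2a}Y(a,a)+\int_a^t\!\!\int_a^s\ee^{t'+s'}f(t',s')\,\dd s'\dd t' .
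\]
If $f\ge VY+h$ on $[a,t]^2$ with $h\ge0$, iterating this inequality gives
\begin{equation}\label{duhamel}
Y(t,t)\ge G_V(t,t;a,a)\,Y(a,a)+\iint_{[a,t]^2}G_V(t,t;t',s')\,h(t',s')\,\dd s'\dd t' .
\end{equation}

We call a kernel \emph{positive} if it is both pointwise nonnegative and positive semidefinite.

\begin{lemma}\label{lem:apriori}
We have $q\le\max\{q_0,g^2\|\phi\|_\infty^2\}$ and $C>0$. The kernels $C^\theta$ are Lipschitz, uniformly in $\theta$. The kernels $C^\theta$, $F[C^\theta]$ and $C-C^\theta$ are positive, and $C^0=0$. If $g>1$, then $\inf q>0$.
\end{lemma}

\begin{proof}
The upper bound and the Lipschitz bound follow from \eqref{hilbert} and $|\Psi|\le g\|\phi\|_\infty$. By \eqref{series} we have $F[C]=V_CC$, where
\begin{equation}\label{VC}
V_C(t,s):=\sum_{n\text{ odd}}b_n(q(t))\,b_n(q(s))\,C(t,s)^{n-1}\in[0,g^2].
\end{equation}
Hence $C=q_0G_{V_C}(\cdot,\cdot\,;0,0)>0$.

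Let $Y_0=0$ and $Y_{k+1}=\theta q_0\ee^{-t-s}+\cI F[Y_k]$. Positivity is preserved by sums, pointwise products and $\cI$. By \eqref{series} and the identity $C^n-Y^n=(C-Y)\sum_jC^jY^{n-1-j}$, both $Y_k$ and $C-Y_k$ are positive for all $k$. Since $|F'|\le g^2$, these Picard iterates converge to $C^\theta$. This proves the positivity statements and $C^0=0$.

For $g>1$ choose $q_1\in(0,q_0]$ with $b(q_1)>1$. If $q(t)<q_1$, let $a<t$ be the last time with $q(a)=q_1$. Then \eqref{duhamel} with $V=b(q_1)^2$ gives $q(t)\ge q_1\ee^{-2(t-a)}I_0(2b(q_1)(t-a))\gtrsim1$.
\end{proof}

The next lemma shows that an additional potential near the diagonal, however small, increases the exponential growth rate. This is the renewal mechanism familiar from pinning models \cite{Gi}.

\begin{lemma}\label{lem:growth}
Let $V\ge0$ be bounded and let $\Lambda$ be a Lipschitz function such that
\begin{equation}\label{return}
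G_V(t,t;a,a)\ge\frac{\kappa\,\ee^{\Lambda(t)-\Lambda(a)}}{1+t-a}\qquad\text{for all }0\le a\le t .
\end{equation}
For every $\delta\in(0,1]$ there are $\kappa',\mu>0$ with the following property. If $Y$ has source $f$ and $f\ge(V+\delta\mathbf 1_{|t-s|\le\delta})Y$ on $[a,a']^2$, then
\[
Y(a',a')\ge\kappa'\,\ee^{\Lambda(a')-\Lambda(a)+\mu(a'-a)}\,Y(a,a).
\]
\end{lemma}

\begin{proof}
For $s'\le t'\le s'+\delta\le t$ we have $Y(t',s')\ge\ee^{-\delta}Y(s',s')$. Shrinking the domain of integration in \eqref{green} gives $G_V(t,t;t',s')\ge\ee^{-\delta}G_V(t,t;t',t')$. Thus, by \eqref{duhamel}, the function $y(t):=\ee^{-\Lambda(t)}Y(t,t)$ satisfies
\[
y(t)\ge\frac{\kappa\,y(a)}{1+t-a}+\kappa_1\int_{\delta\le r\le t-a}\frac{y(t-r)}{1+r}\,\dd r,\qquad a\le t\le a',
\]
where $\kappa_1>0$ depends only on $\kappa$, $\delta$ and the Lipschitz constant. Since $\int^\infty\dd r/(1+r)=\infty$, there are $L,\mu>0$ with $\kappa_1\int_\delta^L\ee^{-\mu r}(1+r)^{-1}\dd r\ge1$. Put $\kappa':=\kappa\ee^{-\mu L}/(1+L)$. The first term gives $y(t)\ge\kappa'\ee^{\mu(t-a)}y(a)$ for $t\le a+L$. The second term extends this bound to $[a,a']$ in steps of length $\delta$.
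\end{proof}

To verify \eqref{return} for $V_C$ we split a series according to the length of its words and apply the Cauchy--Schwarz inequality, as is done with Haagerup's inequality \cite{Ha}.

\begin{lemma}\label{lem:return}
If $g>1$, then $V_C$ satisfies \eqref{return} with $\Lambda=0$.
\end{lemma}

\begin{proof}
The kernel $V_C$ is continuous and positive semidefinite. So $V_C(t,s)=\langle e_t,e_s\rangle$ for a continuous curve $e_t$ in a separable Hilbert space $H_1$. Since
\[
\langle x_t\otimes e_t,x_s\otimes e_s\rangle=F[C](t,s)=\langle\Psi(x_t),\Psi(x_s)\rangle,
\]
the assignment $x_t\otimes e_t\mapsto\Psi(x_t)$ extends to a linear isometry on the closed span of these tensors. Let $H':=H\oplus\ell^2$. By embedding the orthogonal complement of that span in $\ell^2$, we extend it to a linear isometry $A:H'\otimes H_1\to H'$. The operators $A_ty:=A(y\otimes e_t)$ on $H'$ satisfy
\[
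A_t^*A_s=V_C(t,s)\,\mathrm{Id},\qquad\partial_tx_t=-x_t+A_tx_t .
\]
Therefore $x_t=\sum_{k\ge0}y_k$, where
\[
y_k:=\ee^{a-t}\int_{a<t_1<\dots<t_k<t}A_{t_k}\cdots A_{t_1}x_a\,\dd t_1\cdots\dd t_k .
\]
By \eqref{green} we have $\sum_k|y_k|^2=q(a)\,G_{V_C}(t,t;a,a)$. Also $|y_k|\le|x_a|\,(g(t-a))^k/k!$. Hence for every $n$,
\[
\frac{|x_t|}{|x_a|}\le\big(n\,G_{V_C}(t,t;a,a)\big)^{1/2}+2^{-n}\ee^{2g(t-a)} .
\]
The left side is bounded below by Lemma \ref{lem:apriori}. Choosing $n=\lceil K(1+t-a)\rceil$ with $K$ large proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chaos}}

Part (1) is contained in Lemma \ref{lem:apriori}. By that lemma there is $\delta\in(0,1]$ such that
\begin{equation}\label{strip}
b_3(q(t))\,b_3(q(s))\,C(t,s)^2\ge\delta\qquad\text{for }|t-s|\le\delta .
\end{equation}
The left side is a lower bound for $F'[C]-V_C$. So Lemmas \ref{lem:growth} and \ref{lem:return}, applied to $Y=M$, give part (2).

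The left side of \eqref{strip} is also a lower bound for $V_C-V$, where $V(t,s):=b(q(t))b(q(s))$. By \eqref{bessel} this $V$ satisfies \eqref{return} with $\Lambda(t)=2\int_0^t(b(q)-1)$. We apply Lemma \ref{lem:growth} to $Y=C$. Since $q$ is bounded above and below, we obtain
\begin{equation}\label{subcrit}
2\int_a^t\big(b(q(t'))-1\big)\dd t'\le K_1-2\mu(t-a),\qquad 0\le a\le t,
\end{equation}
for some $K_1,\mu>0$.

Let $p_\theta(t):=C^\theta(t,t)$ and $D:=C-C^\theta$. Write $F[C^\theta](t,s)=\langle f_t,f_s\rangle$ for a continuous curve $f_t$ in a Hilbert space. By \eqref{mfe}, $C^\theta(t,s)=\langle y_t,y_s\rangle$, where $\partial_ty_t=-y_t+f_t$ and $y_0$ is orthogonal to all $f_t$, with $|y_0|^2=\theta q_0$. Thus \eqref{defR} gives
\[
\partial_tp_\theta\le-2p_\theta+2\sqrt{p_\theta}\,|f_t|\le\big(2(b(q)-1)+K_2p_\theta^2\big)p_\theta .
\]
Fix $\eta\in(0,\inf q)$ with $K_2(\ee^{K_1}\eta)^2<\mu$. By \eqref{subcrit} and a continuity argument,
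\begin{equation}\label{after}
p_\theta(a)\le\eta\quad\Longrightarrow\quad p_\theta(t)\le\ee^{K_1}\eta\,\ee^{-\mu(t-a)}\quad\text{for all }t\ge a .
\end{equation}

Next, $D$ has source $F[C]-F[C^\theta]$, and by \eqref{series},
\[
F[C]-F[C^\theta]\ge\big(V_C+b_3(q(t))\,b_3(q(s))\,(C^\theta)^2\big)D .
\]
If $p_\theta\ge\eta$ on $[a,a']$, then $C^\theta\ge\eta/2$ on a strip around the diagonal of $[a,a']^2$, whose width does not depend on $\theta,a,a'$. Since $D(a',a')\lesssim1$, Lemmas \ref{lem:growth} and \ref{lem:return} yield, after decreasing $\mu$,
\begin{equation}\label{before}
p_\theta\ge\eta\ \text{ on }[a,a']\quad\Longrightarrow\quad D(a,a)\lesssim\ee^{-\mu(a'-a)} .
\end{equation}

Let $t_\theta$ be the first time with $p_\theta\le\eta$. Since $D(0,0)=(1-\theta)q_0$, \eqref{before} gives $\ee^{\mu t_\theta}\lesssim(1-\theta)^{-1}$. Together with \eqref{after} this proves part (3).

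For part (4) let $s<t$ and $a':=(t+s)/2$. The minimum of $p_\theta$ over $[0,a']$ is continuous in $\theta$. It vanishes at $\theta=0$ and exceeds $\eta$ at $\theta=1$, so we may choose $\theta$ such that it equals $\eta$. Then \eqref{after} gives $p_\theta(t)\lesssim\ee^{-\mu(t-a')}$, and \eqref{before} gives $D(s,s)\lesssim\ee^{-\mu(a'-s)}$. As $C^\theta$ and $D$ are positive semidefinite,
\[
C(t,s)\le\sqrt{p_\theta(t)p_\theta(s)}+\sqrt{D(t,t)D(s,s)}\lesssim\ee^{-\mu(t-s)/4}.
\]
This completes the proof. \qed

\subsection{The stationary solution}\label{sec:stat}

We first discuss \eqref{scs}. If $Z'$ is an independent copy of $Z$, then
\[
\frac{2\Var\Phi(rZ)}{r^4}=\E\Big(\int_{|Z'|}^{|Z|}\frac{\phi(rx)}{r}\,\dd x\Big)^2 .
\]
By Assumption \ref{ass}, $\phi(x)/x$ decreases strictly from $1$ to $0$ on $(0,\infty)$. Hence so does the right side, as a function of $r$, and $q_*$ exists and is unique for $g>1$. Since $\partial_y\E\,\Phi(x)\Phi(x')=\E\,\phi(x)\phi(x')$, the equation for $q_*$ is equivalent to
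\begin{equation}\label{energy}
q^2=2\int_0^qF(y;q,q)\,\dd y .
\end{equation}
Conservation of energy now gives $(\Delta')^2=\Delta^2\big(1-\sum_n\frac2{n+1}b_n(q_*)^2\Delta^{n-1}\big)$. The last factor is strictly decreasing on $[0,q_*]$ and has a simple zero at $q_*$. Thus $\Delta$ is even, positive and exponentially decaying, and $W(\pm\infty)=b(q_*)^2<1$. As observed in \cite{SCS}, $\Delta'$ is an eigenfunction of $\partial_\tau^2+W$ with eigenvalue $1$, and it changes sign. Hence $E>1$, and $E$ is an eigenvalue with a bounded positive eigenfunction $\psi_0$.

\begin{proof}[Proof of Lemma \ref{lem:select}]
Let $q(t)\to q_\infty$, which is positive by Lemma \ref{lem:apriori}. The kernels $C(a+\cdot,a+\cdot)$ are equicontinuous. Any limit point $Y$ as $a\to\infty$ is symmetric, equals $q_\infty$ on the diagonal, and satisfies
\begin{equation}\label{eternal}
\ee^{t+s}Y(t,s)=\int_{-\infty}^t\int_{-\infty}^s\ee^{t'+s'}F\big(Y(t',s');q_\infty,q_\infty\big)\dd s'\dd t' .
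\end{equation}
Combining this identity at $(t,t)$, $(s,s)$ and $(t,s)$, we find for $s\le t$
\[
Y(t,s)=q_\infty\cosh(t-s)-\frac12\iint_{[s,t]^2}\ee^{t'+s'-t-s}F\big(Y(t',s');q_\infty,q_\infty\big)\dd s'\dd t' .
\]
For two symmetric solutions of this equation, $m(\tau):=\sup_{|t-s|\le\tau}|Y_1-Y_2|$ obeys $m(\tau)\le g^2\tau\ee^\tau\int_0^\tau m$, so $m=0$. The equation is invariant under translations along the diagonal, and therefore $Y(t,s)=y(t-s)$ for an even function $y$. By \eqref{eternal}, $y''=y-F(y;q_\infty,q_\infty)$. By Theorem \ref{thm:chaos} (4), $y$ tends to zero at infinity, and then so does $y'$. Conservation of energy shows that $q_\infty$ solves \eqref{energy}. Hence $q_\infty=q_*$ and $y=\Delta$. The convergence is uniform in $\tau$, again by Theorem \ref{thm:chaos} (4).

We turn to $\widehat M:=\ee^{t+s}M=1+\int_0^t\int_0^sF'[C]\widehat M$. Fix a small $\eta\in(0,\inf W)$, and choose $a$ such that $|F'[C](t,s)-W(t-s)|\le\eta$ for $t,s\ge a$. We compare $\widehat M$ with functions $Y=\ee^{k(t+s)}\psi(t-s)$, $k>0$, which satisfy
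\begin{equation}\label{test}
Y(t,s)=\int_{-\infty}^t\int_{-\infty}^s\ee^{k(t'+s')}(k^2\psi-\psi'')(t'-s')\,\dd s'\dd t' .
\end{equation}

For the upper bound take $k^2=E+3\eta$ and $\psi=\psi_0+\eta'$. Since $W\le E$ outside a compact set, we have $k^2\psi-\psi''\ge(W+2\eta)\psi$ if $\eta'>0$ is small. For $t,s\ge a$ we get
\[
Y\ge\frac{\eta\eta'}{k^2}\,\ee^{k(t+s)}+\int_a^t\!\!\int_a^s(W+\eta)Y,\qquad
\widehat M\le\widehat M(t,a)+\widehat M(a,s)+\int_a^t\!\!\int_a^s(W+\eta)\widehat M .
\]
Here $\widehat M(t,a)\le I_0(2g\sqrt{ta})$ grows subexponentially. Iterating these inequalities shows that $\widehat M$ is bounded by a multiple of $Y$ on $[a,\infty)^2$.

For the lower bound let $\psi\ge0$ be the top Dirichlet eigenfunction of $\partial_\tau^2+W$ on a bounded interval, extended by zero. Choose the interval so large that its eigenvalue exceeds $E-\eta$. With $k^2=E-2\eta$ we have $k^2\psi-\psi''\le(W-\eta)\psi$ as measures. Since $\psi$ has compact support, \eqref{test} gives $Y\le K+\int_a^t\int_a^s(W-\eta)Y$ for some $K=K(\eta)$. On the other hand $\widehat M\ge1+\int_a^t\int_a^s(W-\eta)\widehat M$, so $Y\le K\widehat M$. We set $s=t$ and let $\eta\to0$.
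\end{proof}

\section{Proof of Theorem \ref{thm:crit} and Lemma \ref{lem:near}}\label{sec:near}

In this section $1\le g\le2$, and constants do not depend on $g$.

\subsection{Diffusive scaling}

We have $\E\,\phi(\sqrt qZ)^2<q$ for $q>0$, and $\E\,\phi(\sqrt qZ)^2=q-2q^2+O(q^3)$. Since $q$ is bounded, it follows that $|\Psi(x_t)|\le(g-\kappa q)|x_t|$, and so $\partial_tq\le2q(g-1-\kappa q)$. This gives
\begin{equation}\label{qbound}
q(t)\lesssim g-1+(1+t)^{-1}.
\end{equation}
Introduce the new time $\mathsf t:=\int_0^tb(q)$, which is comparable to $t$, and set
\[
v(\mathsf t,\mathsf s):=q_0^{-1}\ee^{t+s-\mathsf t-\mathsf s}\,C(t,s).
\]
From now on all functions are expressed in the new time, which we again call $t$. The bound \eqref{qbound} remains valid. By \eqref{mfe} and \eqref{defR}, $v=\ee^{-t-s}+\cI((1+\cV)v)$, where $\cV:=C^2R(C;q(t),q(s))$. Put $\Gamma(t,s):=\ee^{-t-s}I_0(2\sqrt{ts})$ and extend functions by zero outside the quadrant. Then
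\begin{equation}\label{veq}
v=\Gamma+\Gamma*(\cV v),\qquad\partial_t\log\frac{q(t)}{v(t,t)}=-2\chi(q(t)),\qquad\chi:=\frac1b-1 .
\end{equation}
The second equation follows from the definition of $v$. On the range of $q$, the derivative $\chi'$ is bounded above and below by positive constants.

By \eqref{qbound}, $0\le\cV\le\omega(t)\omega(s)$ with $\omega(t)^2:=K((g-1)^2+(1+t)^{-2})$. We apply \eqref{bessel} with $\beta=(1+\omega^2)^{1/2}$ and obtain
\begin{equation}\label{vbound}
\Gamma\le v\le\ee^{-t-s}I_0\big(2\sqrt{\hat t\hat s}\,\big),\qquad\hat t:=t+K\big(1+(g-1)^2t\big).
\end{equation}
On any square where $(g-1)^2t$ and $(g-1)^2s$ are bounded, it follows that
\begin{equation}\label{source}
v\lesssim\Gamma(t+K,s+K),\qquad\cV v\le f_*+K(g-1)^2\,\Gamma(t+K,s+K),
\end{equation}
with constants depending on that bound, where
\[
f_*(t,s):=K\big((1+t)^{-2}+(1+s)^{-2}\big)\Gamma(t+K,s+K).
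\]

The series $\Gamma=\ee^{-t-s}\sum_k(ts)^k/k!^2$ gives $\int_0^\infty\Gamma(t,s)\dd s=1$. In particular $f_*$ is integrable. The asymptotics of $I_0$ give
\begin{equation}\label{gauss}
\Gamma(t,s)\lesssim(1+t)^{-1/2}\,\ee^{-(t-s)^2/8t},\qquad s\le t .
\end{equation}
For a parameter $\eps>0$ we use the variables
\[
T:=\eps^2(t+s)/2,\qquad\xi:=\eps(t-s),\qquad T_\pm:=T\pm\eps|\xi|/2,
\]
so that $T_+=\eps^2\max\{t,s\}$ and $T_-=\eps^2\min\{t,s\}$. Let $\Gamma_\eps(T,\xi):=\eps^{-1}\Gamma(t,s)$. The series gives $\int\Gamma_\eps\,\dd\xi=1-\ee^{-4T/\eps^2}\le1$. As $\eps\to0$, the function $\Gamma_\eps$ converges locally uniformly in $T>0$ to the heat kernel $\Gamma_0:=(4\pi T)^{-1/2}\ee^{-\xi^2/4T}\mathbf 1_{T>0}$. By Scheff\'e's lemma,
\begin{equation}\label{L1}
\ee^{-T/2}\Gamma_\eps\to\ee^{-T/2}\Gamma_0\quad\text{in }L^1(\R^2).
\end{equation}

\begin{lemma}\label{lem:compact}
The following hold along any sequence $\eps\to0$.
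\begin{enumerate}
\item[(1)] Suppose that $|f_\eps(T,\xi)|\lesssim\ee^{T/2}\mathbf 1_{T\le0}$, or that $|f_\eps(T,\xi)|\lesssim T^{-1/2}\mathbf 1_{0<T\le T_0}$. Then a subsequence of $\Gamma_\eps*f_\eps$ converges locally uniformly to a continuous function. If $f_\eps\to f$ almost everywhere, the limit is $\Gamma_0*f$.
\item[(2)] If $0\le f(t,s)\le f_*(t,s)$, then $\eps^{-1}(\Gamma*f)(t,s)-\Gamma_0(T,\xi)\iint f\to0$, uniformly in $f$ and locally uniformly in $(T,\xi)\in(0,\infty)\times\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case of (1), \eqref{L1} allows us to replace $\Gamma_\eps$ by $\Gamma_0$. The convolutions of a fixed integrable function with uniformly bounded functions are equicontinuous, which gives the claim. In the second case, the part of $f_\eps$ with $T\le\eta$ contributes $O(\sqrt\eta)$, and the rest is bounded.

For (2), note that $\eps^{-1}\Gamma(t-t',s-s')-\Gamma_0(T,\xi)\to0$ for fixed $(t',s')$. By \eqref{gauss} this expression is bounded when $t'\le t/2$ or $s'\le s/2$, so dominated convergence applies there. On $[t/2,t]\times[s/2,s]$ we have $f_*\lesssim\eps^5$, while the integral of $\Gamma(t-t',s-s')$ is $O(\eps^{-2})$.
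\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
For $g=1$, \eqref{source} gives $\cV v\le f_*$ on the whole quadrant. By Lemma \ref{lem:compact} (2) with $\eps=t^{-1/2}$, the function $\sqrt t\,v(t,t)$ converges to some $m_0\in(0,\infty)$. Since $q\to0$ and $\chi(q)=q+O(q^2)$, \eqref{veq} gives
\[
\partial_t\frac{v(t,t)}{q(t)}=(2+o(1))\,v(t,t)=(2+o(1))\,m_0t^{-1/2}.
\]
Thus $v(t,t)/q(t)=(4+o(1))m_0\sqrt t$, that is, $tq(t)\to1/4$. The ratio of the new and the original time tends to $1$, because $b(q)\to1$.
\end{proof}

For the rest of the section $g>1$ is close to $1$. We define $\bar q$ and $\eps$ by
\[
b(\bar q)=1,\qquad\eps:=\bar q/\sqrt3 .
\]
Then $\bar q/(g-1)\to1$ as $g\downarrow1$, and we use $\eps$ as the parameter in place of $g$. The unknown is the triple $\ba_\eps=(c,\ell,z)$, where
\[
c(T,\xi):=\frac{C(t,s)}{\sqrt{q(t)q(s)}},\qquad\ell(\eps^2t):=\log\frac{v(t,t)}{\eps},\qquad z(\eps^2t):=\frac{q(t)}{\bar q}.
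\]
The function $c$ is even in $\xi$, takes values in $[0,1]$, and satisfies $c(T,0)=1$. With $\bar\ell(T,\xi):=(\ell(T_+)+\ell(T_-))/2$ we have $\eps^{-1}v=\ee^{\bar\ell}c$, and \eqref{veq} becomes
\begin{align}
\ee^{\bar\ell}c&=\Gamma_\eps+\Gamma_\eps*(\ee^{\bar\ell}\cN),\label{E1}\\
\partial_T(\log z-\ell)&=-2\eps^{-2}\chi(\bar qz).\label{E2}
\end{align}
Here, with $z_\pm:=z(T_\pm)$,
\[
\cN:=3z_+z_-c^3\,R\big(\bar q\sqrt{z_+z_-}\,c\,;\bar qz_+,\bar qz_-\big).
\]
As $\eps\to0$, $\cN$ converges to $2z_+z_-c^3$ in $C^1$ as a function of $(c,z_+,z_-)\in[0,1]\times[\frac12,2]^2$. On this set $\cN$ and its first derivatives are $O(c^2)$.

Equation \eqref{E2} will be used through the following observation. If $y$ and $k$ are continuous and $\partial_T(y-k)=-\alpha y$ with $\alpha\ge\alpha_0\ge0$ on $[S,T]$, then
\begin{equation}\label{slave}
|y(T)|\le\ee^{-\alpha_0(T-S)}|y(S)|+\sup_{[S,T]}|k-k(T)| .
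\end{equation}
Indeed, we may assume $k(T)=0$. With the increasing function $\pi(U):=\exp(-\int_U^T\alpha)$ we then have $y(T)=\pi(S)(y(S)-k(S))-\int_S^Tk\,\dd\pi$.

\subsection{The equation at $\eps=0$}

Formally, \eqref{E2} forces $z=1$ as $\eps\to0$, and \eqref{E1} becomes a nonlocal heat equation. In this subsection and in Section \ref{sec:ancient}, primes on functions of $(T,\xi)$ denote derivatives in $\xi$. We write $\sigma(\xi):=\sech\xi$, so that $\sigma''=\sigma-2\sigma^3$.

\begin{lemma}\label{lem:pde}
Let $v$ be positive and continuous on $(0,\infty)\times\R$ and even in $\xi$. Suppose that $c:=v/v(T,0)\le1$, that $v/\Gamma_0$ is bounded for bounded $T$, and that
\[
v=\Gamma_0+\Gamma_0*(2c^2v).
\]
Then $c(T,\cdot)\to\sigma$ uniformly as $T\to\infty$, and $\log v(T,0)-T$ has a finite limit.
\end{lemma}

\begin{proof}
\emph{Step 1: Small times.} Iterating the equation gives $\Gamma_0\le v\le\ee^{2T}\Gamma_0$. We have $\partial_Tv-v''=2v^3/v(T,0)^2$. By interior parabolic estimates $v$ is H\"older continuous, hence so is the right side. Repeating this, we see that $v$ is smooth and that its derivatives are bounded for $T$ in compact subsets of $(0,\infty)$. By interpolation they tend to zero as $|\xi|\to\infty$.

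The function $v_S(T,\xi):=\sqrt S\,v(ST,\sqrt S\xi)$ solves the same equation with a factor $S$ on the right side, and $v_S-\Gamma_0=O(S)$ for $T\in[\frac14,1]$. The same estimates therefore give, as $S\to0$,
\begin{equation}\label{small}
v_S(1,\xi)=\Gamma_0(1,\xi)+O(S),\qquad c(S,\sqrt S\xi)=\ee^{-\xi^2/4}+O(S)\qquad\text{in }C^2(\R).
\end{equation}
Let $m(T):=-c''(T,0)$. Then $m=1/(2T)+O(1)$ for small $T$, and
\begin{equation}\label{ceq}
\partial_T\log v(T,0)=2-m,\qquad\partial_Tc=c''+f(c),\qquad f(c):=(m-2)c+2c^3 .
\end{equation}

On $\xi\ge0$ the derivative $v'$ solves $\partial_Tv'-v'''=6c^2v'$ and vanishes at $\xi=0$. By \eqref{small} its positive part stays bounded as $T\to0$. It also tends to zero for each $\xi>0$, since $|v'|^2\le2v\sup_\xi|v''|$. Comparison with the heat semigroup gives $v'\le0$. By the strong maximum principle, $c'<0$ and $c<1$ for $\xi>0$.

\emph{Step 2: A gradient bound.} We claim that for all $T>0$,
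\begin{equation}\label{steep}
m\ge1,\qquad c\le\sigma .
\end{equation}
We use an auxiliary function of the type introduced by Friedman and McLeod \cite{FM}. Fix $a\in(0,1)$, let $w(c):=c\sqrt{1-c^2}$, and put $P:=c'+aw(c)$ for $\xi\ge0$. This function vanishes at $\xi=0$ and at infinity. With subscripts denoting derivatives in $c$, \eqref{ceq} gives
\[
\partial_TP-P''=\big(f_c+aw_{cc}(2aw-P)\big)P+a\big(w_cf-f_cw-a^2w_{cc}w^2\big).
\]
Here $w_{cc}=c(2c^2-3)(1-c^2)^{-3/2}<0$, and
\[
w_cf-f_cw-a^2w_{cc}w^2=-\frac{c^3}{\sqrt{1-c^2}}\Big(m-a^2+2(1-a^2)(1-c^2)\Big).
\]
Let $T_*\in(0,\infty]$ be the first time at which $m=a^2$. Since $P\le aw$ and $f_c\le m+4$, we have $\partial_TP-P''\le(m+4)P$ wherever $P>0$ and $T\le T_*$. For fixed $T\le T_*$ and small $S$, the maximum principle gives
\[
\sup P(T,\cdot)\le\ee^{\int_S^T(m+4)}\sup P(S,\cdot)\le K_T\,S^{-1/2}\sup P(S,\cdot).
\]
We estimate the last supremum with \eqref{small}. For $\xi\le\sqrt S$ we have $c'\le-\kappa\xi/S$ and $w(c)\lesssim\xi/\sqrt S$, so $P\le0$. For $\xi\ge\sqrt S$ we have $c'\le S^{-1/2}(-c/2+O(S))$. There $P>0$ forces $c=O(S)$, and then $P\le c=O(S)$. Letting $S\to0$, we conclude that $P\le0$ up to time $T_*$.

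Suppose $T_*<\infty$, and let $m_4:=c''''(T_*,0)$. At time $T_*$ we have $(c')^2\ge mc^2(1-c^2)$. The terms of order $\xi^2$ on the two sides agree, and those of order $\xi^4$ give
\[
-\tfrac13mm_4\ge-m\big(\tfrac54m^2+\tfrac1{12}m_4\big),
\]
that is, $m_4\le5m^2$. Differentiating \eqref{ceq} twice at $\xi=0$ yields
\[
\partial_Tm=m^2+4m-m_4\ge4m(1-m)>0\qquad\text{at }T_* .
\]
This is impossible, since $m>a^2$ before $T_*$. Hence $T_*=\infty$. As $a\uparrow1$ we obtain $m\ge1$ and $c'\le-w(c)$. The latter says that $(\operatorname{arcsech}c)'\ge1$ for $\xi>0$, which proves \eqref{steep}.

\emph{Step 3: Convergence.} The function $h:=c-\sigma$ satisfies $-\sigma\le h\le0$, $h(T,0)=0$ and
\[
\partial_Th=h''-h+6\sigma^2h+(m-1)c+2h^2(c+2\sigma).
\]
Let $\psi:=-\sigma'$. This is a probability density on $(0,\infty)$, with $\psi(0)=0$ and $\psi''-\psi+6\sigma^2\psi=0$. Integrating by parts, we find for $\mathcal H:=\int_0^\infty\psi|h|$ that
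\[
-\partial_T\mathcal H=(m-1)\int_0^\infty\psi c+2\int_0^\infty\psi h^2(c+2\sigma)\ge(m-1)\int_0^\infty\psi c+4\mathcal H^3 .
\]
Thus $\mathcal H\to0$. Since $c$ is monotone in $\xi\ge0$ and $0\le c\le\sigma$, it converges to $\sigma$ uniformly. Then $\int_0^\infty\psi c\to1/2$, so $\int_1^\infty(m-1)\dd T<\infty$. By \eqref{ceq} this proves the last claim.
\end{proof}

\subsection{Convergence on bounded intervals}

For two triples $\ba_i=(c_i,\ell_i,z_i)$ we define their distance at time $U$ by
\[
d(U;\ba_1,\ba_2):=\sup_{T_+=U}|c_1-c_2|+\Big|\log\frac{z_1(U)}{z_2(U)}\Big|+\sup_{U-1\le T\le U}\big|(\ell_1-\ell_2)(U)-(\ell_1-\ell_2)(T)\big| .
\]
The first supremum runs over the points where both functions are defined. We write $d(U;\ba)$ for the distance from $\ba$ to the triple $\ba_*:=(\sigma(\xi),T,1)$.

\begin{lemma}\label{lem:finite}
Every sequence $\eps\to0$ has a subsequence along which $d(U;\ba_\eps)$ converges, locally uniformly in $U>1$, to a function that tends to zero as $U\to\infty$.
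\end{lemma}

\begin{proof}
By a diagonal argument it suffices to work on $T_+\le T_0$, with constants depending on $T_0$. On this square we split $\cV v=f_1+f_2$ with $f_1:=\min\{\cV v,f_*\}$. By \eqref{source} and \eqref{gauss}, $0\le\eps^{-3}f_2\lesssim T^{-1/2}$. Equation \eqref{E1} reads
\[
\ee^{\bar\ell}c=\Gamma_\eps+\eps^{-1}\Gamma*f_1+\Gamma_\eps*(\eps^{-3}f_2).
\]
Along a subsequence $1+\iint f_1\to m_0\in[1,\infty)$, and by Lemma \ref{lem:compact} we may assume that $\ee^{\bar\ell}c$ converges locally uniformly in $T>0$ to a continuous function $v_0$. By \eqref{vbound} and \eqref{source}, $\Gamma_0\le v_0\lesssim\Gamma_0$. Hence $\ell\to\log v_0(\cdot,0)$ and $c\to c_0:=v_0/v_0(T,0)$ locally uniformly.

We next show that $z\to1$. We have $z(0)\ge1$ for small $\eps$, and $1\lesssim\ee^\ell\lesssim\eps^{-1}$ on $[0,T_0]$. By \eqref{E2}, $\log z-\ell$ increases whenever $z<1$. It follows that $\eps\lesssim z\lesssim\eps^{-1}$. The right side of \eqref{E2} thus equals $-\alpha\log z$ with $\alpha\gtrsim(\eps|\log\eps|)^{-1}$. Now \eqref{slave}, with $y=\log z$, $k=\ell$ and $T-S=\sqrt\eps$, gives $z\to1$ locally uniformly in $T>0$.

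At fixed $(T,\xi)$ we have $\eps^{-3}f_1=O(\eps^2)$. Therefore $\eps^{-3}f_2=\ee^{\bar\ell}\cN-\eps^{-3}f_1\to2c_0^2v_0$, and $v_0/m_0$ satisfies the hypotheses of Lemma \ref{lem:pde}. Finally, \eqref{source} and \eqref{gauss} give $c\lesssim\ee^{-\kappa\xi^2}$ for $1\le T_+\le T_0$, so the convergence of $c$ is uniform in $\xi$. The claim follows from Lemma \ref{lem:pde}.
\end{proof}

\subsection{Uniqueness of ancient solutions}\label{sec:ancient}

An \emph{ancient solution} with parameter $\eps\ge0$ is a continuous triple $(c,\ell,z)$, defined for $T_+\le0$, which satisfies \eqref{E2} and
\begin{equation}\label{anc}
\ee^{\bar\ell}c=\Gamma_\eps*(\ee^{\bar\ell}\cN).
\end{equation}
We require that $c$ is even in $\xi$, $0\le c\le1$, $c(T,0)=1$ and $\ell(0)=0$. For $\eps=0$, equation \eqref{E2} is replaced by $z=1$, and $\cN=2c^3$. Thus $\ba_*$ is an ancient solution with $\eps=0$.

The equations are invariant under time translations and under adding a constant to $\ell$. Whenever we translate a triple, we also subtract a constant so that $\ell(0)=0$. If $d(\cdot\,;\ba)\le\delta$ on an interval containing the four times involved, then
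\begin{equation}\label{ratio}
\bar\ell(T-S,\xi-\rho)-\bar\ell(T,\xi)\le\delta-(1-\delta)S\qquad\text{for }(S,\rho)\in\operatorname{supp}\Gamma_\eps .
\end{equation}
This holds because the two arguments of $\ell$ decrease by the nonnegative amounts $S\pm\eps\rho/2$.

\begin{lemma}\label{lem:unique}
There is $\delta\in(0,\frac1{10})$ such that for each $\eps\in[0,\delta]$ there is at most one ancient solution $\ba$ with $\sup_{U\le0}d(U;\ba)\le\delta$.
\end{lemma}

\begin{proof}
Suppose not. Then there are sequences $\delta\to0$ and $\eps\in[0,\delta]$, and pairs of such solutions, with
\[
\eta:=\sup_{U\le0}d(U;\ba_1,\ba_2)\in(0,2\delta].
\]
We omit the index of the sequence. After a translation, $d(0;\ba_1,\ba_2)\ge\eta/2$, while $d(U;\ba_1,\ba_2)\le\eta$ for all $U\le0$.

\emph{Step 1: Linearization.} We have $|\ell_1-\ell_2|\le\eta(1+|T|)$. By \eqref{ratio}, the function $f:=(\ee^{\bar\ell_1}\cN_1-\ee^{\bar\ell_2}\cN_2)/\eta$ is $O(\ee^{T/2})$ on $T_+\le0$. By Lemma \ref{lem:compact} (1), whose proof also allows $\eps=0$, we may assume that
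\[
\ee^{-T}\big(\ee^{\bar\ell_1}c_1-\ee^{\bar\ell_2}c_2\big)/\eta\to p
\]
locally uniformly, with $p$ continuous. Setting $\xi=0$ shows that $(\ell_1-\ell_2)/\eta\to k:=p(\cdot,0)$. It follows that $(c_1-c_2)/\eta\to h:=p-k\sigma$.

Let $y:=\eta^{-1}\log(z_1/z_2)$, so that $|y|\le1$. If $\eps>0$, then \eqref{E2} gives $\partial_T(y-(\ell_1-\ell_2)/\eta)=-\alpha y$ with $\alpha\gtrsim1/\eps$. Hence $y\to0$ locally uniformly by \eqref{slave}. Therefore $f\to\ee^T(6\sigma^2h+2\sigma^3k)$, and in the sense of distributions
\begin{equation}\label{peq}
\partial_Tp=p''-p+6\sigma^2p-4\sigma^3p(T,0),\qquad T<0 .
\end{equation}
Moreover $h$ is even, $|h|\le1$, $h(T,0)=0$, $k(0)=0$, and $|k(T)-k(S)|\le1$ for $|T-S|\le1$.

\emph{Step 2: The limit vanishes.} The function $\sigma$ solves \eqref{peq}. So for every $U\le0$ the function $p-k(U)\sigma$ is a solution bounded by $2$ on $[U-1,U]\times\R$. By interior parabolic estimates, $h$ and $k$ are smooth and all their derivatives are bounded. We obtain
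\[
\partial_Th=(\partial_\xi^2+6\sigma^2-1)h-(\partial_Tk)\,\sigma,\qquad\partial_Tk=h''(T,0),
\]
where the second equation is the first one at $\xi=0$. We now apply the Darboux--Crum transformation \cite{Cr}; see \cite{NW} for other explicitly solvable nonlocal stability problems. Let $B_n:=\partial_\xi+n\tanh\xi$ and
\[
B:=B_1B_2=\partial_\xi^2+3\tanh\xi\,\partial_\xi+2 .
\]
Direct calculation gives $B_n(\partial_\xi^2+n(n+1)\sigma^2)=(\partial_\xi^2+n(n-1)\sigma^2)B_n$ and $B\sigma=\sigma^3$. Thus the bounded function $j:=Bh$ satisfies $j(T,0)=\partial_Tk$ and
\[
\partial_Tj=j''-j-j(T,0)\,\sigma^3 .
\]
By Duhamel's formula from time $-\infty$,
\[
|j|\le\|j\|_\infty\,(1-\partial_\xi^2)^{-1}\sigma^3=\tfrac12\|j\|_\infty\,\sigma .
\]
Hence $j=0$ and $k=0$. Since $Bh=0$ and $h=h'=0$ at $\xi=0$, also $h=0$.

\emph{Step 3: Large $\xi$.} By Step 2, the last two terms of $d(0;\ba_1,\ba_2)$ are $o(\eta)$. So there are points with $T_+=0$ and $|c_1-c_2|\ge\eta/4$, and at these points $|\xi|\to\infty$. Divide \eqref{anc} by $\ee^{\bar\ell_i(T,\xi)}$ and subtract the two resulting equations. The left sides of \eqref{ratio} for the two solutions differ by at most $\eta(1+S)$. Since $\cN$ and its derivatives are $O(c^2)$, we get
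\[
\frac{|c_1-c_2|(T,\xi)}{\eta}\lesssim\iint\Gamma_\eps(S,\rho)\,\ee^{-S/2}\big(\sigma(\xi-\rho)+\delta\big)^2\dd\rho\,\dd S .
\]
By \eqref{L1} the right side tends to zero, which is a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:near}}

Take $\delta$ from Lemma \ref{lem:unique} and the subsequence from Lemma \ref{lem:finite}. Choose $T_1\ge2$ such that the limit function in Lemma \ref{lem:finite} is at most $\delta/2$ on $[T_1,\infty)$. The function $d(\cdot\,;\ba_\eps)$ is continuous. Let $U_\eps\in[T_1,\infty]$ be the first time after $T_1$ at which it reaches $\delta$. Then $U_\eps\to\infty$. Below, $\eps$ is small and constants may depend on $T_1$.

\emph{Step 1: The initial layer is forgotten.} We claim that for $8T_1\le T_+\le U_\eps$,
\begin{equation}\label{forget}
c=\ee^{-\bar\ell}\,\Gamma_\eps*\big(\ee^{\bar\ell}\cN\,\mathbf 1_{T_-\ge T_1}\big)+O(\ee^{-T_+/4}).
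\end{equation}
Let $f(t',s')$ be the restriction of $\cV v$ to the set $\min\{t',s'\}<T_1\eps^{-2}$. By \eqref{source}, its integral over $\max\{t',s'\}\le4T_1\eps^{-2}$ is $O(1)$. Elsewhere on its support the smaller variable is at most a quarter of the larger one, and \eqref{vbound} gives $f\lesssim\ee^{-\max\{t',s'\}/8}$.

Now let $t\ge s$ and $t\ge8T_1\eps^{-2}$. By \eqref{gauss}, $\Gamma(t-t',s-s')\lesssim\eps$ for $t'\le t/2$. The integral of $f$ over $t'>t/2$ is $O(\eps)$. Thus $\eps^{-1}(\Gamma+\Gamma*f)(t,s)\lesssim1$. On the other hand, $\ee^{\ell(U)}\gtrsim\ee^{U/2}$ for $0\le U\le U_\eps$. This follows from $v\ge\Gamma$ on $[0,T_1]$ and from $d\le\delta$ afterwards. Hence $\ee^{-\bar\ell}\lesssim\ee^{-T_+/4}$, and \eqref{E1} gives \eqref{forget}.

\emph{Step 2: $U_\eps=\infty$ for small $\eps$.} Suppose that $U_\eps<\infty$ along a further subsequence, and translate $U_\eps$ to $0$. By \eqref{ratio} the source in \eqref{forget} is then $O(\ee^{T/2})$ on $T_+\le0$. By Lemma \ref{lem:compact} (1) we may assume that $\ee^{\bar\ell}c$, and hence $\ell$ and $c$, converge locally uniformly to continuous limits. By \eqref{slave}, $z\to1$ locally uniformly. The limit is therefore an ancient solution with parameter $0$ and $d\le\delta$. By Lemma \ref{lem:unique} it equals $\ba_*$.

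Since the distance at time $0$ is $\delta$, there must be points with $T_+=0$, $|\xi|\to\infty$ and $c\to\delta$. On the support of the source we have $\cN\le3c^3\le3(\sigma+\delta)^3$. At these points \eqref{forget}, \eqref{ratio} and \eqref{L1} give
\[
c\le o(1)+6\iint\Gamma_\eps(S,\rho)\,\ee^{-S/2}\big(\sigma(\xi-\rho)+\delta\big)^3\dd\rho\,\dd S\ \longrightarrow\ 12\delta^3<\delta .
\]
This is a contradiction.

\emph{Step 3: Fixed $\eps$.} Fix a small $\eps\le\delta$ with $U_\eps=\infty$. By Lemma \ref{lem:apriori} and \eqref{E2}, the functions $c,\ell,z$ are globally Lipschitz, with constants that may now depend on $\eps$. So the translates of $\ba_\eps$ by times $U\to\infty$ are precompact for locally uniform convergence. By \eqref{forget}, \eqref{ratio} and dominated convergence, every limit point is an ancient solution with parameter $\eps$ and $d\le\delta$. By Lemma \ref{lem:unique} there is only one limit point. In particular $z(U)$ converges as $U\to\infty$, and so does $q$. \qed

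\appendix
\section{The Large $N$ Limit}

We use the following special case of the master theorem of Golikov and Yang \cite{GY}. Since $X^*$ does not appear, the limit takes the form given in \cite{Ya}.

\begin{theorem}[\cite{GY}]\label{thm:GY}
Let $X$ satisfy Assumption \ref{ass} (1), and let $z^1,z^2\in\R^N$ be standard Gaussian vectors, independent of each other and of $X$. Let $\psi$ and $\psi_2,\psi_3,\dots$ be smooth functions whose derivatives of all orders are polynomially bounded. For $k\ge2$ put $z^{k+1}:=X\psi_k(z^1,\dots,z^k)$, where $\psi_k$ acts on each coordinate. Then for every $k$,
\[
\frac1N\sum_{i=1}^N\psi(z_i^1,\dots,z_i^k)\to\E\,\psi(Z^1,\dots,Z^k)\qquad\text{in probability}.
\]
Here $(Z^j)$ is a centered Gaussian sequence, $Z^1$ and $Z^2$ are standard and independent of each other and of the rest, and $\E Z^{j+1}Z^{k+1}=\E\,\psi_j(Z^1,\dots,Z^j)\psi_k(Z^1,\dots,Z^k)$ for $j,k\ge2$.
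\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Write $\|\cdot\|_N:=N^{-1/2}\|\cdot\|$ for vectors. Under our assumptions, Lata{\l}a's theorem \cite{La} gives $\sup_N\E\|X\|<\infty$. So it suffices to work on the event that $\|X\|$, $\|u_0\|_N$ and $\|\zeta\|_N$ are at most $L$, and on a time interval $[0,L]$. Constants may depend on $L$.

Apply the Euler scheme with step $h$ to $u$, $u^\theta$ and to \eqref{hilbert}. The errors are $O(h)$ in $\|\cdot\|_N$ and in $H$, uniformly in $N$. Each iterate $u^{(k)}$ is a linear combination of $u_0$, $\zeta$ and earlier vectors $X\phi(u^{(j)})$, so Theorem \ref{thm:GY} applies. By induction, the Gaussian variables attached to the vectors $gX\phi(u^{(j)})$ can be taken to be $\mathsf Z(\Psi(x^{(j)}))$, where $x^{(j)}$ is the corresponding iterate in $H$. Indeed, these have the required covariances and are independent of $\mathsf Z(h_0)$ and $\mathsf Z(h_1)$. We let $N\to\infty$ and then $h\to0$. It follows that the empirical law of the coordinates of $(u_t,u_s^\theta)$ converges in probability, in the quadratic Wasserstein distance, to the law of $(\mathsf Z(x_t),\mathsf Z(x_s^\theta))$. This identifies $C^\theta$.

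For the Jacobian let $\alpha:=\sqrt{q_0(1-\theta^2)}$ and $w_t:=(u_t^\theta-u_t)/\alpha$, with $\theta$ close to $1$. The empirical law of $w_t$ converges to a centered Gaussian law with variance $2(C-C^\theta)(t,t)/\alpha^2$. The function $(C-C^\theta)/(q_0(1-\theta))$ solves the second equation in \eqref{mfe} with $F'[C]$ replaced by $\int_0^1F'[rC+(1-r)C^\theta]\dd r$. Hence this variance is bounded and tends to $M(t,t)$ as $\theta\to1$. Next,
\[
\partial_tw=-w+gX\big(\phi'(u)w+e\big),\qquad|e_i|\lesssim|w_i|\min\{\alpha|w_i|,1\},
\]
and $\|w_0-\zeta\|_N\lesssim\alpha$. The Wasserstein convergence gives $\|e_t\|_N\le K\alpha+o(1)$ in probability for each $t$, and $\|e_t\|_N$ is bounded. The vector $J_t\zeta$ solves the same equation with $e=0$. By Gronwall's inequality and dominated convergence, $\|w_t-J_t\zeta\|_N\le K\alpha+o(1)$ in probability. Letting $\theta\to1$, we obtain $\|J_t\zeta\|_N^2\to M(t,t)$ in probability.

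Finally, $J_t$ is independent of $\zeta$ and $\|J_t\|\le\ee^{g\|X\|t}$. Given $(X,u_0)$ with $\|X\|\le L$, the variable $\|J_t\zeta\|_N^2$ has mean $N^{-1}\tr J_t^*J_t$ and variance $O(1/N)$. This identifies $M(t)$.
\end{proof}

\end{document}
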